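\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}

\def\Z{\mathbb Z}
\def\E{\mathsf E}
\def\Gr{\mathbf G}
\def\Rel{\mathcal R}
\def\eps{\varepsilon}
\def\Cay{\mathbf{Cay}}
\def\Hom{{\rm Hom}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\begin{center}
\textbf{ON RAMSEY CAYLEY GRAPHS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Abstract.
\end{center}

{\it \small
We prove Alon's conjecture on Ramsey Cayley graphs for all finite groups, abelian or not, whose order $N$ is coprime to $6$. Every such group has a Cayley graph with clique and independence numbers at most $(2+o(1))\log_2 N$, which is their size in a random graph on $N$ vertices.
}

\bigskip
\section{Introduction}
\label{sec:introduction}

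Let $\Gr$ be a multiplicative group of order $N$ and let $S=S^{-1}\subset \Gr\setminus\{1\}$. The {\it Cayley graph} $\Cay(S,\Gr)$ has vertex set $\Gr$, and $x,y$ are adjacent when $x^{-1}y\in S$. A set of vertices is {\it homogeneous} if it is a clique or an independent set. We write $h(S)$ for the largest size of a homogeneous set in $\Cay(S,\Gr)$, and $\log$ for the logarithm to base $2$.

By Erd\H{o}s \cite{E}, homogeneous sets in a random graph on $N$ vertices have size at most $(2+o(1))\log N$ with high probability. N.~Alon \cite{A} conjectured that {\it every finite group has a Cayley graph with $h(S)=O(\log N)$}.

For a uniformly random $S$ the bound $O(\log^2 N)$ is in \cite{AO}. B.~Green \cite{Green}, working with sum graphs, obtained $O(\log N)$ for cyclic groups, and Green and Morris \cite{GM} obtained $(2+o(1))\log N$ for prime $N$. Conlon, Fox, Pham and Yepremyan \cite{CFPY} proved the bound $O(\log N\log\log N)$ for all groups. In vector spaces over a fixed finite field this is the true order of magnitude, see \cite{Green}, \cite{CFPY}, so a uniformly random set cannot prove the conjecture. The first part of the next theorem is from \cite{CFPY}. The second is due to C.~Schildkraut \cite{Sch}, and its abelian case is again from \cite{CFPY}.

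\begin{theorem}
Alon's conjecture holds\\
$(i)$ for finite vector spaces of characteristic at least $5$;\\
$(ii)$ for all groups whose order lies in a certain set of density one.
\label{t:known}
\end{theorem}

For vector spaces of characteristic $1 \pmod 4$ the paper \cite{CFPY} even gives self--complementary Cayley graphs with $h(S)\le (2+o(1))\log N$. On the other hand, Theorem \ref{t:known} does not cover, for instance, general groups of order $5^m$. Our main result removes all assumptions on the structure of the group once its order is coprime to $6$, and it retains the constant of Erd\H{o}s.

\begin{theorem}
Let $\Gr$ be any group of order $N$ with $\gcd(N,6)=1$. Then there is a set $S=S^{-1}\subset\Gr\setminus\{1\}$ such that
$$
h(S)\le (2+o(1))\log N \quad (N\to\infty)\,,
$$
uniformly in $\Gr$.
\label{t:main}
\end{theorem}

In particular, the conjecture is true for all $p$--groups with $p\ge5$. Section \ref{sec:proof} contains a slightly more general statement, which also gives part $(ii)$ of Theorem \ref{t:known} with the explicit bound $(4+o(1))\log N$. We do not prove the conjecture for all groups: the method says nothing new about $\Z_2^m$ and $\Z_3^m$.

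The main new tool is a count of sets with a given number of quotients. Throughout the paper
$$
\kappa=1 \ \mbox{ if $N$ is odd}, \qquad \kappa=2 \ \mbox{ if $N$ is even}.
$$

\begin{theorem}
Let $\Gr$ be any group of order $N$, and let $n\ge2$, $K\ge1$, $\eps\in(0,1]$. The number of sets $A\subset\Gr$ with $|A|=n$ and $|A^{-1}A|\le Kn$ is at most $n^{4n}N^d$, where
\begin{equation}\label{f:d}
d=(1+\eps)\kappa K+O\big((K/\eps)^{2/3}\log n\big)\,.
\end{equation}
\label{t:count}
\end{theorem}

The corresponding bound in \cite{CFPY} is $N^{C(K+\log n)}(CK)^n$ with an absolute constant $C$. When $K/\log^3 n\to\infty$, our exponent is $(\kappa+o(1))K$, and the coefficient $\kappa$ is best possible. Indeed, take $\Gr=\Z_5^m$ or $\Z_2^m$ and fix a subgroup of order $n/(\kappa K)$. There are at least $(N/n)^{\kappa K}$ unions of $\kappa K$ of its cosets, and each of them has at most $Kn$ differences.

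The proof of Theorem \ref{t:count} develops an idea that Konyagin and Shkredov \cite{KS} used for the edge density of random Cayley sum graphs. As long as a certain energy is large, they extract a piece of small additive dimension, and sets of small dimension are few enough for a union bound. Their extraction step needs commutativity and loses logarithmic factors. We replace it by a step that works in every group and whose total cost is $o(K)$ generators in the above range. Once the energy has become small, what remains is counted with the correct constant. Counting sets through their linear relations goes back to \cite{Green}, and a process of merging components appears in \cite{CFPY}.

Theorem \ref{t:count} disposes of homogeneous sets with large $K$. Those with small $K$ are excluded by the construction of $S$, and here we borrow two ideas. The first, from \cite{CFPY}, is to put an element and its square on different sides of $S$. The second, from \cite{Sch}, is that an approximate subgroup of a solvable group contains many commuting elements.

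Section \ref{sec:model} gives the construction and treats abelian groups. Theorem \ref{t:count} is proved in section \ref{sec:dimension}, and Theorem \ref{t:main} in section \ref{sec:proof}. The only deep result needed for Theorem \ref{t:main} is the theorem of Feit and Thompson \cite{FT} that groups of odd order are solvable.

\bigskip
\section{Definitions and preliminary results}
\label{sec:definitions}

Implied constants in $O(\cdot)$ and $\ll$ are absolute. For $T\subset\Gr$, the set of products of $m$ elements of $T$ is denoted by $T^m$. We call $T$ {\it symmetric} if $T=T^{-1}$ and $1\in T$. The {\it $3$--rank} of a group is the largest $r$ for which it contains a copy of $\Z_3^r$.

The {\it energy} of a map $\ell$ defined on a finite non--empty set $\Omega$ is
\begin{equation}\label{f:CS}
\E(\ell):=|\{(\omega,\omega')\in\Omega\times\Omega ~:~ \ell(\omega)=\ell(\omega')\}|\ \ge\ \frac{|\Omega|^2}{|\ell(\Omega)|}\,,
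\end{equation}
where the inequality is that of Cauchy--Schwarz. For $\Omega=X\times Y$ and $\ell(x,y)=x^{-1}y$ this is the usual energy of two sets.

A {\it relation} in a set $A\subset\Gr$ is a quadruple $(a,b,c,d)$ of its elements with $a^{-1}b=c^{-1}d$. For a family $\Rel$ of relations, let $\Hom(\Rel)$ be the set of maps $f:A\to\Gr$ such that
$$
f(a)^{-1}f(b)=f(c)^{-1}f(d) \quad \mbox{ for all } (a,b,c,d)\in\Rel\,.
$$
The {\it dimension} $\dim(A)$ is the least integer $d$ such that $|\Hom(\Rel)|\le N^d$ for some family $\Rel$ of at most $|A|$ relations in $A$.

\begin{lemma}
At most $n^{4n}N^d$ sets $A\subset\Gr$ satisfy $|A|=n$ and $\dim(A)\le d$.
\label{l:count}
\end{lemma}

{\bf Proof.}
Write $A=\{a_1,\dots,a_n\}$ and record $\Rel$ as a list of exactly $n$ quadruples of indices, padded by $(1,1,1,1)$ if necessary. There are $n^{4n}$ lists. The list of $A$ defines a system of equations in $n$ unknowns with at most $N^d$ solutions, and $(a_1,\dots,a_n)$ is one of them.
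$\hfill\Box$

\bigskip

The next two lemmas are essentially known. The first is a form of \cite[Proposition 4.5]{Tao}. The second comes from the sampling method of Croot and Sisask \cite{CS}, see also \cite{Sanders}. Both are proved in the Appendix.

\begin{lemma}
Let $A\subset\Gr$ be non--empty, $|A^{-1}A|\le K|A|$, and put $M=4K^4$. Then there are a symmetric set $T$ and a set $B\subset T$ such that $|B|\ge |A|/(2K)$, $B^{-1}B\subset A^{-1}A$, and
$$
|T^j|\le M^j|B| \quad \mbox{ for all } j\ge1\,.
$$
\label{l:Tao}
\end{lemma}

\begin{lemma}
Let $M\ge2$, let $m$ be a positive integer, and let $T\subset\Gr$ be a symmetric set with $|T^j|\le M^j|T|$ for all $j\ge1$. Then there are a symmetric set $U$ and a number $D\ge1$ such that
$$
U^m\subset T^4\,,\qquad \log D\ll m^2\log(mM)\log M\,,
$$
and every subgroup $H\le\Gr$ satisfies
\begin{equation}\label{f:UH}
|T^4\cap H|\le D|U\cap H|\,,\qquad |T|\le D\,[\Gr:H]\,|U\cap H|\,.
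\end{equation}
\label{l:CS}
\end{lemma}

\bigskip
\section{A model case}
\label{sec:model}

Here we construct the graph and, assuming Theorem \ref{t:count}, obtain Theorem \ref{t:main} for abelian groups. Proposition \ref{p:graph} and Lemma \ref{l:pigeon} hold in every finite group and will be used again later.

Put $J=\{1,2,4,8,16\}$. We say that a set $A\subset\Gr$ is {\it blocked} if there is an element $g$ of odd order at least $5$ such that $g^j\in A^{-1}A$ for all $j\in J$.

\begin{proposition}
Let $\eta\in(0,1]$, let $N$ be sufficiently large in terms of $\eta$, and put $n=\lceil(2\kappa+\eta)\log N\rceil$. Then every group of order $N$ has a Cayley graph in which\\
$(i)$ no blocked set is homogeneous;\\
$(ii)$ no set $A$ with $|A|=n$ and $|A^{-1}A|\ge n\log^4 n$ is homogeneous.
\label{p:graph}
\end{proposition}

{\bf Proof.}
We colour the sets $[g]=\{g,g^{-1}\}$, $g\ne1$, red and blue, and let $S$ be the union of the red ones.

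Consider first those $[g]$ for which $g$ has odd order at least $5$. The map $[g]\mapsto[g^2]$ permutes them. It has no fixed points, since $g^2=g^{\pm1}$ implies $g^3=1$. Cut each cycle of this permutation into {\it blocks} of two or three consecutive terms. Give each block a uniformly random non--constant colouring, and give each remaining $[g]$ a uniformly random colour. All these choices are independent.

Five successive terms $[g],[g^2],[g^4],[g^8],[g^{16}]$ of a cycle always include a whole block, because one of the first three is the first term of a block. Hence they receive both colours, and $(i)$ holds for every outcome.

In a block of size $b$, any $i\ge1$ prescribed terms are all red with probability
$$
\frac{2^{b-i}-1}{2^b-2}\le 2^{-i}\,,
$$
and the same is true for blue. If $|A^{-1}A|=s$, then $A^{-1}A\setminus\{1\}$ consists of at least $(s-1)/2$ sets $[g]$. So $A$ is homogeneous with probability at most $2\cdot2^{-(s-1)/2}\le 3\cdot 2^{-s/2}$.

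Let $s=Kn$ with $K\ge\log^4n$, and take $\eps=(\log n)^{-1/5}$. Then $(K/\eps)^{2/3}\log n\le\eps K$ and $n\log n\le\eps s$. By Theorem \ref{t:count}, the logarithm of the number of $n$--sets with $|A^{-1}A|=s$ is at most
$$
4n\log n+(\kappa+O(\eps))K\log N\le\Big(\frac{\kappa}{2\kappa+\eta}+O(\eps)\Big)s\le\Big(\frac12-\frac{\eta}{20}\Big)s
$$
for large $N$. Thus $(ii)$ fails with probability at most $3\sum_{s\ge n}2^{-\eta s/20}<1$.
$\hfill\Box$

\bigskip

It remains to show that a set with few quotients is blocked. For this it is enough to find many commuting elements.

\begin{lemma}
Let $A,B,T,M$ be as in Lemma \ref{l:Tao}, and let $Z\le\Gr$ be an abelian subgroup of odd order and of $3$--rank at most $r$. If
$$
|T^4\cap Z|>3^rM^{129}\,,
$$
then $A$ is blocked.
\label{l:pigeon}
\end{lemma}

{\bf Proof.}
The map $x\mapsto x^3$ is at most $3^r$--to--one on $Z$. So there is a set $Q\subset T^4\cap Z$ with $|Q|>M^{129}$ whose elements have distinct cubes. Consider the map
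$$
\big((b_j)_{j\in J},\,x\big)\mapsto (b_jx^j)_{j\in J}\,,\qquad b_j\in B,\ x\in Q\,.
$$
Its domain has more than $M^{129}|B|^5$ points, and its image has at most
$$
\prod_{j\in J}|T^{4j+1}|\le M^{129}|B|^5
$$
points. Hence two different points of the domain satisfy $b_jx^j=c_jy^j$ for all $j\in J$, and necessarily $x\ne y$. Put $g=yx^{-1}$. Since $x$ and $y$ commute, we have $g^3\ne1$ and $g^j=c_j^{-1}b_j\in A^{-1}A$ for $j\in J$. The order of $g$ is odd, so it is at least $5$.
$\hfill\Box$

\bigskip

{\bf Proof of Theorem \ref{t:main} for abelian groups.}
Fix $\eta\in(0,1]$ and take the graph from Proposition \ref{p:graph}. Suppose that $A$ is a homogeneous set of size $n$. By $(ii)$, Lemma \ref{l:Tao} applies with $K=\log^4n$, and for large $N$ it gives $|T|\ge n/(2K)>M^{129}$. By Lemma \ref{l:pigeon} with $Z=\Gr$ and $r=0$ the set $A$ is blocked, contrary to $(i)$.
$\hfill\Box$

\bigskip
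\section{On energy and dimension}
\label{sec:dimension}

Theorem \ref{t:count} follows from Lemma \ref{l:count} and the next result, which is an analogue of Freiman's dimension lemma for arbitrary finite groups.

\begin{proposition}
Let $A\subset\Gr$, $|A|=n\ge2$, $|A^{-1}A|\le Kn$ and $\eps\in(0,1]$. Then
$$
\dim(A)\le(1+\eps)\kappa K+O\big((K/\eps)^{2/3}\log n\big)\,.
$$
\label{p:dim}
\end{proposition}

Fix $A,K,\eps$ for the rest of the section and put
\begin{equation}\label{f:param}
L=\kappa K\,,\qquad t=\big\lceil(128L/\eps)^{1/3}\big\rceil\,,\qquad \delta=t^{-2}\,.
\end{equation}

Let $\Lambda\subset A$ and let $\Rel$ be a family of relations in $A$. Two maps $f,f'\in\Hom(\Rel)$ are {\it compatible} if they agree on $\Lambda$. For $a,b\in A$ write $a\sim b$ if
$$
f(a)=f'(a)\iff f(b)=f'(b)\qquad\mbox{for all compatible } f,f'\,.
$$
This is an equivalence relation. Let $q$ be the number of its classes and let $C(a)$ be the class of $a$. A map from $\Hom(\Rel)$ is determined by its values on $\Lambda$ and at one point of each class. Therefore
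\begin{equation}\label{f:Hom}
|\Hom(\Rel)|\le N^{|\Lambda|+q}\,.
\end{equation}
When $\Lambda$ or $\Rel$ is enlarged, there are fewer compatible pairs, so classes can only merge. In particular, the quantity
$$
\Phi=\frac1n\sum_{a\in A}\log|C(a)|\ \in[0,\log n]
$$
cannot decrease.

\begin{lemma}
Suppose that $q-1\ge(1+\eps)L$. Then $\Lambda$ and $\Rel$ can be enlarged, without increasing $|\Rel|+q$, in one of the following ways:\\
$(a)$ $|\Lambda|$ grows by at most $2$, and $q$ drops by at least $\delta q/2$;\\
$(b)$ $|\Lambda|$ grows by at most $2t$, and $\Phi$ grows by at least $1/(4t)$.
\label{l:step}
\end{lemma}

{\bf Proof.}
Number the classes so that $|C_1|\ge\dots\ge|C_q|$, and write $i(a)=j$ if $a\in C_j$. Let $X$ contain one element of each class, and put
$$
\Omega=\{(x,y)\in X\times A ~:~ i(y)<i(x)\}\,.
$$
The sequences $q-j$ and $|C_j|$ are both non--increasing, so Chebyshev's sum inequality gives
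$$
|\Omega|=\sum_{j=1}^q(q-j)|C_j|\ge\frac{(q-1)n}{2}\,.
$$
Define $\ell$ on $\Omega$ by $\ell(x,y)=\{x^{-1}y,\,y^{-1}x\}$ if $N$ is odd, and by $\ell(x,y)=x^{-1}y$ if $N$ is even. A group of odd order has no involutions, so in both cases $|\ell(\Omega)|\le Ln/2$. By (\ref{f:CS}), the assumption on $q$, and (\ref{f:param}),
\begin{equation}\label{f:excess}
\E(\ell)-|\Omega|\ge\frac{(q-1)n}{2}\Big(\frac{q-1}{L}-1\Big)\ge\frac{\eps(q-1)^2n}{4L}\ge\frac{\eps q^2n}{16L}\ge\frac{8q^2n}{t^3}\,.
\end{equation}

Call $(x,y,x',y')$ a {\it coincidence} if $(x,y)$ and $(x',y')$ are distinct points of $\Omega$ with the same value of $\ell$, and $i(y')\le i(y)$. Call it {\it flat} if $i(y')=i(y)$. By (\ref{f:excess}) and symmetry there are at least $4q^2n/t^3$ coincidences. Each of them provides a relation in $A$, namely
\begin{equation}\label{f:rel}
x^{-1}y=(x')^{-1}y'\qquad\mbox{or}\qquad x^{-1}y=(y')^{-1}x'\,,
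\end{equation}
where the second form is needed only for odd $N$. In particular, $x,y,x'$ leave at most two possibilities for $y'$. For $y\in A$, let $\Gamma_y$ be the directed graph on $X$, with loops allowed, whose arcs are the pairs $(x,x')$ occurring in some coincidence $(x,y,x',y')$.

We say that a relation {\it links} $a$ and $b$ if $a\sim b$ after it is added to $\Rel$. In each of the equations (\ref{f:rel}) any three entries determine the fourth. Hence, if all compatible maps agree at two entries of a coincidence, its relation links the other two entries. This remains true when some entries are equal.

In each case below we first enlarge $\Lambda$ and then link several pairs, one after another. A relation is added to $\Rel$ only if the pair it links is not yet equivalent. Thus each added relation lowers $q$, and $|\Rel|+q$ does not increase. Note also that if each of more than $\delta q$ classes is merged with some other class, then $q$ drops by at least $\delta q/2$.

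\medskip

{\it Case 1. Some vertex $x$ of some $\Gamma_y$ has out--degree greater than $\delta q$.}
Add $x$ and $y$ to $\Lambda$. Every out--neighbour $x'$ of $x$ can now be linked with the corresponding $y'$, and $i(y')<i(x')$. This gives $(a)$.

\medskip

{\it Case 2. Some vertex $x'$ of some $\Gamma_y$ has in--degree greater than $\delta q$.}
Add $x'$ and $y$ to $\Lambda$. Every in--neighbour $x$ of $x'$ can be linked with the corresponding $y'$, and $i(y')\le i(y)<i(x)$. Again we get $(a)$.

\medskip

{\it Case 3. For some $y$, more than $\delta q$ elements $x$ occur in flat coincidences $(x,y,x',y')$.}
Add $y$ to $\Lambda$. Compatible maps now agree on the whole of $C(y)$, and hence at $y'$. If $x'\ne x$, then the relation links $x$ and $x'$, which lay in different classes.

If $x'=x$, then $y'\neq y$. So the relation has the second form in (\ref{f:rel}), and $N$ is odd. A map $f$ that respects this relation satisfies
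$$
\big(f(x)f(y)^{-1}\big)^2=f(y')f(y)^{-1}\,.
$$
Squaring is a bijection on a group of odd order, so $f(x)$ is determined by $f(y)$ and $f(y')$. Thus the relation links $x$ and $y$, which also lay in different classes. Once more we get $(a)$.

\medskip

{\it Case 4. None of the previous cases occurs.}
Then there are at most $2(\delta q)^2n\le2q^2n/t^3$ flat coincidences, and so at least $2q^2n/t^3$ non--flat ones. Let $\Gamma'_y\subset\Gamma_y$ consist of the arcs that come from non--flat coincidences, and let $p_yq^2$ be the number of these arcs. We have
\begin{equation}\label{f:py}
p_y\le\delta\,,\qquad \sum_{y\in A}p_y\ge\frac{n}{t^3}\,.
\end{equation}
Choose $u_1,\dots,u_t,v_1,\dots,v_t\in X$ uniformly and independently. Let $\xi_y$ be the number of pairs $(j,k)$ for which $(u_j,v_k)$ is an arc of $\Gamma'_y$. Then $\mathbb E\,\xi_y=t^2p_y$. All in--degrees and out--degrees are at most $\delta q$. Splitting the second moment according to the number of shared indices, we obtain
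$$
\mathbb E\,\xi_y^2\le t^2p_y+2t^3\delta p_y+t^4p_y^2\le4t^2p_y\,.
$$
By the Cauchy--Schwarz inequality, $\mathbb P(\xi_y>0)\ge t^2p_y/4$. In view of (\ref{f:py}), some choice of the points $u_j,v_k$ gives $\xi_y>0$ for at least $n/(4t)$ elements $y$.

Add these points to $\Lambda$. Each $y$ with $\xi_y>0$ can be linked with an element $y'$ such that $i(y')<i(y)$. The class of $y'$ was at least as large as that of $y$, so $|C(y)|$ at least doubles. This gives $(b)$.
$\hfill\Box$

\bigskip

{\bf Proof of Proposition \ref{p:dim}.}
Start from $\Lambda=\Rel=\emptyset$, where $q=n$, and apply Lemma \ref{l:step} as long as $q-1\ge(1+\eps)L$. A step of type $(a)$ multiplies $q$ by at most $1-\delta/2$, so there are at most $2t^2\log n$ such steps. Since $\Phi\le\log n$, there are at most $4t\log n$ steps of type $(b)$. Hence the process stops, and at that moment
$$
|\Rel|\le n\,,\qquad q<(1+\eps)L+1\,,\qquad |\Lambda|\le12t^2\log n\,.
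$$
The result follows from (\ref{f:Hom}) and (\ref{f:param}).
$\hfill\Box$

\bigskip
\section{The proof of the main result}
\label{sec:proof}

In a non--abelian group the subgroup $Z$ for Lemma \ref{l:pigeon} has to be found. The next lemma does this. Combined with Lemma \ref{l:CS}, it is a variant of Schildkraut's theorem \cite{Sch} on approximate subgroups of solvable groups, and we give a proof in the form that we use.

\begin{lemma}
Let $\Gr_0$ be a solvable subgroup of $\Gr$, let $m\ge4$ and $D\ge1$. Let $U$ be symmetric, $U^m\subset W\subset\Gr$, and suppose that $|W\cap H|\le D|U\cap H|$ for all subgroups $H\le\Gr_0$. If
\begin{equation}\label{f:noab}
|W\cap Z|<2^m\quad\mbox{ for every abelian } Z\le\Gr_0\,,
\end{equation}
then $\log|U\cap\Gr_0|\ll m^2(m+\log D)$.
\label{l:solv}
\end{lemma}

{\bf Proof.}
Let $\lambda\ge1$. We say that a subgroup $H\le\Gr_0$ has property $P(\lambda)$ if, for every $Y\le H$ and every central subgroup $Z$ of $Y$ with $U\cap Y\not\subset Z$, there is $z\in(U\cap Y)\setminus Z$ such that
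$$
|\{uzu^{-1} ~:~ u\in U\cap Y\}|\le\lambda\,.
$$
We first show that
\begin{equation}\label{f:P}
H\mbox{ has }P(\lambda)\quad\Longrightarrow\quad|U\cap H|\le2^m(D\lambda)^m\,.
\end{equation}

Suppose that $H$ has $P(\lambda)$ and that the inequality fails. Put $Y_0=H$ and $Z_0=\{1\}$. We construct elements $z_1,\dots,z_m\in U$ and subgroups $Y_j\le H$ such that $Z_j=\langle z_1,\dots,z_j\rangle$ is a central subgroup of $Y_j$ and
$$
z_j\notin Z_{j-1}\,,\qquad |U\cap Y_j|>2^m(D\lambda)^{m-j}\,.
$$
Given $Y_{j-1}$ and $Z_{j-1}$, assumption (\ref{f:noab}) shows that $U\cap Y_{j-1}\not\subset Z_{j-1}$. Take $z_j$ from property $P(\lambda)$, and let $Y_j$ be its centralizer in $Y_{j-1}$. Some fibre of the map $u\mapsto uz_ju^{-1}$ on $U\cap Y_{j-1}$ has at least $|U\cap Y_{j-1}|/\lambda$ elements. For $u_0,u$ in this fibre, $u_0^{-1}u\in U^2\cap Y_j\subset W\cap Y_j$. Hence $|U\cap Y_j|\ge|U\cap Y_{j-1}|/(D\lambda)$, as needed.

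Since $z_j\notin Z_{j-1}$ for all $j$, the $2^m$ products $z_1^{e_1}\cdots z_m^{e_m}$ with $e_j\in\{0,1\}$ are distinct. They lie in $W\cap Z_m$, which contradicts (\ref{f:noab}). This proves (\ref{f:P}).

We apply (\ref{f:P}) twice. First let $H\le\Gr_0$ satisfy $|U\cap[H,H]|\le2^m$. For $u,z\in U\cap H$ the commutator $uzu^{-1}z^{-1}$ lies in $W\cap[H,H]$, a set of size at most $2^mD$. So $H$ has $P(2^mD)$, and therefore
\begin{equation}\label{f:lambda1}
|U\cap[H,H]|\le2^m\quad\Longrightarrow\quad|U\cap H|\le\lambda_1:=2^m(2^mD^2)^m\,.
\end{equation}

Next we check that $\Gr_0$ has $P(D\lambda_1)$. Let $Y$ and $Z$ be as in the definition, and let $Y=Y^{(0)}\ge Y^{(1)}\ge\dots$ be the derived series of $Y$. By solvability there is a largest $j$ with $U\cap Y^{(j)}Z\not\subset Z$. The subgroup $H=Y^{(j)}Z$ is normal in $Y$, and $[H,H]=Y^{(j+1)}$ because $Z$ is central. Hence $U\cap[H,H]\subset W\cap Z$, and (\ref{f:noab}), (\ref{f:lambda1}) give $|U\cap H|\le\lambda_1$. Take any $z\in(U\cap H)\setminus Z$. Its conjugates by elements of $U\cap Y$ lie in $U^3\cap H\subset W\cap H$, so there are at most $D\lambda_1$ of them.

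Now (\ref{f:P}) gives $|U\cap\Gr_0|\le2^m(D^2\lambda_1)^m$, and it remains to take logarithms.
$\hfill\Box$

\begin{cor}
Let $\Gr_0\le\Gr$ have odd order and $3$--rank $r$. If $A\subset\Gr$ is non--empty, is not blocked, and satisfies $|A^{-1}A|\le K|A|$, then
$$
\log|A|\le\log[\Gr:\Gr_0]+O\big((r+\log(2K))^6\big)\,.
$$
\label{c:blocked}
\end{cor}

{\bf Proof.}
Take $T$ and $M=4K^4$ from Lemma \ref{l:Tao}, and put $m=\lceil129\log M\rceil+2r+1$. Then $2^m>3^rM^{129}$ and $m\ll r+\log(2K)$. By Lemma \ref{l:pigeon}, condition (\ref{f:noab}) holds with $W=T^4$.

Take $U$ and $D$ from Lemma \ref{l:CS}. Since $\log M\le m$, we have $\log D\ll m^4$. The group $\Gr_0$ is solvable by \cite{FT}, so Lemma \ref{l:solv} gives $\log|U\cap\Gr_0|\ll m^6$. Finally, by (\ref{f:UH}),
$$
|A|\le2K|T|\le2KD\,[\Gr:\Gr_0]\,|U\cap\Gr_0|\,,
$$
and the corollary follows.
$\hfill\Box$

\bigskip

Theorem \ref{t:main} is the case $\Gr_0=\Gr$, $r=0$ of the following statement.

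\begin{theorem}
Let $\Gr$ be a group of order $N$. Suppose that it has a subgroup $\Gr_0$ of odd order, of index at most $\sqrt{\log N}$ and of $3$--rank $r\le(\log\log N)^{1/7}$. Then $\Gr$ has a Cayley graph with
$$
h(S)\le(2\kappa+o(1))\log N\quad(N\to\infty)\,,
$$
uniformly in $\Gr$.
\label{t:general}
\end{theorem}

{\bf Proof.}
Fix $\eta\in(0,1]$ and take the graph from Proposition \ref{p:graph}. Suppose that it has a homogeneous set $A$ of size $n=\lceil(2\kappa+\eta)\log N\rceil$. Then $A$ is not blocked and $|A^{-1}A|\le n\log^4n$. Since $n\ge\log N$, Corollary \ref{c:blocked} gives
$$
\log n\le\frac12\log n+O\big((\log n)^{6/7}\big)\,,
$$
which is false for large $N$. Hence $h(S)<n$ as soon as $N$ is large in terms of $\eta$ alone.
$\hfill\Box$

\bigskip

For the last corollary we use a consequence of the classification of finite simple groups: the sum of $1/|H|$ over all non--abelian finite simple groups $H$ converges.

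\begin{cor}
For all $N$ in a set of density one, every group of order $N$ has a Cayley graph with $h(S)\le(4+o(1))\log N$.
\end{cor}

{\bf Proof.}
Let $\gamma>0$. Choose $w\ge3$ so that the terms with $|H|>w$ contribute less than $\gamma$ to the above sum. Let $N_w$ be the largest divisor of $N$ composed of primes not exceeding $w$. Choose an integer $v$ so that the integers with $N_w>v$ have upper density less than $\gamma$. Outside a set of upper density at most $2\gamma$, we then have $N_w\le v$, and every non--abelian simple group of order dividing $N$ has order at most $w$.

Let $\Gr$ have such an order, and let $R$ be its solvable radical. The socle of $\Gr/R$ is a product of non--abelian simple groups, so its order divides $N_w$. The group $\Gr/R$ acts faithfully on its socle, whence $[\Gr:R]\le v!$. By Hall's theorem, $R$ has a subgroup of order coprime to $6$ and of index at most $v$. Thus Theorem \ref{t:general} applies once $\sqrt{\log N}\ge v\cdot v!$. As $\gamma$ is arbitrary, the orders for which it fails to apply to some group have density zero.
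$\hfill\Box$

\bigskip
\section{Appendix}
\label{sec:appendix}

{\bf Proof of Lemma \ref{l:Tao}.}
Let $n=|A|$ and let $\rho(x)$ be the number of pairs $(b,c)\in A\times A$ with $bc^{-1}=x$. The equation $bc^{-1}=b_1c_1^{-1}$ is equivalent to $b_1^{-1}b=c_1^{-1}c$. So (\ref{f:CS}) gives $\sum_x\rho(x)^2\ge n^3/K$.

The set $P=\{x:\rho(x)\ge n/(2K)\}$ is symmetric, and its complement contributes at most $n^3/(2K)$ to the last sum. As $\rho\le n$, we get $\sum_{x\in P}\rho(x)\ge n^2/(2K)$. Hence for some $a\in A$ the set $A'=\{b\in A: ba^{-1}\in P\}$ has at least $n/(2K)$ elements. Put $T=a^{-1}Pa$ and $B=a^{-1}A'$. Then $B\subset T$ and $B^{-1}B\subset A^{-1}A$.

For each $z\in T^j$ fix a representation $z=a^{-1}x_1\cdots x_ja$ with $x_i\in P$. There are at least $(n/(2K))^j$ ways to write all the $x_i$ as $b_ic_i^{-1}$ with $b_i,c_i\in A$. Each of them gives a tuple
$$
(a^{-1}b_1,\ c_1^{-1}b_2,\ \dots,\ c_j^{-1}a)
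$$
of $j+1$ elements of $A^{-1}A$. The product of its entries is $z$, so the tuple determines $z$, and then successively $b_1,c_1,\dots,b_j,c_j$. Therefore
$$
|T^j|\le(Kn)^{j+1}(2K/n)^j\le(2K^2)^{j+1}|B|\le M^j|B|\,.
$$
$\hfill\Box$

\bigskip

{\bf Proof of Lemma \ref{l:CS}.}
Put $k=\lceil8m^2\ln(16mM^3)\rceil$. For a $k$--tuple $\mathbf a=(a_1,\dots,a_k)$ of elements of $\Gr$, write $\mathbf ag=(a_1g,\dots,a_kg)$, and define
$$
F(x)=\frac1{|T|}\sum_{a\in T}1_{T^2}(ax)\,,\qquad F_{\mathbf a}(x)=\frac1k\sum_{i=1}^k1_{T^2}(a_ix)\,.
$$
Then $F=1$ on $T$, $F=0$ outside $T^3$, and $F_{\mathbf ag}(x)=F_{\mathbf a}(gx)$.

Let the $a_i$ be independent and uniform in $T$, so that $F_{\mathbf a}$ also vanishes outside $T^3$. By Hoeffding's inequality, for each $x$ the event $|F_{\mathbf a}(x)-F(x)|>1/(4m)$ has probability at most $2e^{-k/(8m^2)}\le1/(8mM^3)$. Call a tuple from $T$ {\it good} if this event occurs for at most $|T|/(4m)$ points $x$. By Markov's inequality, at least half of the tuples are good.

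The map $(\mathbf a,v)\mapsto\mathbf av$, where $\mathbf a$ is good and $v\in T$, takes at most $|T^2|^k$ values. So there is a tuple $\mathbf w$ for which the set $V=\{v\in T:\mathbf wv^{-1}\mbox{ is good}\}$ satisfies $|V|\ge|T|/(2M^{2k})$. Put
$$
U=VV^{-1}\,,\qquad D=2M^{2k+5}\,.
$$
Then $\log D\ll m^2\log(mM)\log M$ and $|T^5|\le D|V|$.

If $g=vv_1^{-1}$ with $v,v_1\in V$, then both $\mathbf a=\mathbf wv^{-1}$ and $\mathbf ag$ are good. Hence
$$
|F(gx)-F(x)|\le|F(gx)-F_{\mathbf a}(gx)|+|F_{\mathbf ag}(x)-F(x)|\le\frac1{2m}
$$
for all but at most $|T|/(2m)$ points $x$. By telescoping, every $g\in U^m$ satisfies $|F(gx)-F(x)|\le1/2$ for all but at most $|T|/2$ points. Thus $F(gx)>0$ for some $x\in T$, and $g\in T^4$.

Finally, suppose that $V$ meets exactly $s$ right cosets of a subgroup $H$. The coset containing the most points of $V$ gives $|U\cap H|\ge|V|/s$. As $s\le[\Gr:H]$, this yields the second inequality in (\ref{f:UH}). Choose points $v_1,\dots,v_s\in V$ in distinct cosets. The sets $(T^4\cap H)v_i$ are disjoint subsets of $T^5$, so
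$$
|T^4\cap H|\le\frac{|T^5|}{s}\le\frac{D|V|}{s}\le D|U\cap H|\,.
$$
$\hfill\Box$

\end{document}
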